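# The $n$-body problem has no new real-analytic first integral

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$, every $d\ge2$ and all positive masses, we prove that each real-analytic first integral of the Newtonian $n$-body problem in $\mathbb R^d$ is functionally dependent on the classical integrals. The same holds on each single negative energy level. We also prove that the planar problem has no nonconstant rational first integral on any common level of energy and angular momentum, including the level where both vanish.

## 1. Introduction

Fix $n\ge 3$, $d\ge2$ and masses $m_j>0$. Write $q_{jk}=q_j-q_k$, and similarly for other vectors. Put
$$U(q)=\sum_{j<k}\frac{m_jm_k}{|q_{jk}|},\qquad K(v)=\frac12\sum m_j|v_j|^2,\qquad H=K-U,$$
$$Q=\sum m_jq_j,\qquad P=\sum m_jv_j,\qquad C(q,v)=\sum m_j\,q_j\wedge v_j .$$
The classical time-independent first integrals are the components of
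$$\mathcal I=(H,\,P,\,C,\,Q\wedge P).$$
The question whether there are others goes back to Bruns and Poincaré.

### Previous results

- Bruns [3] excluded new *algebraic* integrals; see Julliard-Tosel [10] for a modern proof.
- Poincaré [14] excluded new analytic integrals of the three-body problem that are *also analytic in a small mass parameter*. This gives no conclusion for a fixed choice of masses.
- The theories of Ziglin [16] and Morales–Ramis concern integrals that are meromorphic on a *complex* domain containing a whole complex orbit. For three bodies see Tsygvintsev [15], Boucher–Weil [2] and Morales-Ruiz–Simon [13]. Combot obtained second-order obstructions for potentials of degree $-1$ in [5], and proved in [6] that the planar $n$-body problem is not meromorphically Liouville integrable.
- Maciejewski, Przybylska and Combot [11] proved that the planar $n$-body problem has no *complete* set of commuting rational integrals on a level $H=h$, $C=c$, provided $(h,c)\ne(0,0)$.
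- In the real domain, the usual obstruction to analytic integrals is a chaotic invariant set. Such sets are known for three bodies under conditions on the masses: see Alekseev [1], Moeckel [12], and Guardia–Martín–Paradela–Seara [9].

To my knowledge, no previous result excludes a new real-analytic integral for arbitrary $n$ and given masses.

### New results

Let $\nabla$ be the gradient for the mass inner product $\langle x,y\rangle=\sum m_j\,x_j\cdot y_j$. Fix a plane in $\mathbb R^d$ and a configuration $a$ in it with $\nabla U(a)=-a$. Such a central configuration is obtained by minimizing $U+\frac12\langle q,q\rangle$. Let $J$ be the rotation of this plane by $\pi/2$. The states
$$q=z_1a+z_2Ja,\qquad v=\dot z_1a+\dot z_2Ja,\qquad z\ne0,$$
form a connected invariant manifold $\mathcal K$, on which $z$ solves the Kepler problem. Put $\mathcal K_h=\mathcal K\cap\{H=h\}$.

A function is *real-meromorphic* if it is locally a quotient of real-analytic functions.

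**Theorem A.** *Let $\Omega$ be a connected open subset of the real phase space containing $\mathcal K_h$ for some $h<0$; for example, the whole phase space. Every real-meromorphic first integral $F$ on $\Omega$ is functionally dependent on the classical integrals. More precisely, $F$ is an analytic function of $\mathcal I$ near every point where $F$ is analytic and $d\mathcal I$ has its maximal rank.*

**Corollary.** *For each $h<0$, every real-meromorphic first integral on the level $M_h=\{Q=P=0,\ H=h\}$ is functionally dependent on the angular momentum.*

Negative energy matters here. On $M_h$ with $h\geq0$ we have $\frac d{dt}\langle q,v\rangle=U+2h>0$. So each orbit crosses $\{\langle q,v\rangle=0\}$ at most once, and transversally. On the open set of orbits that cross it, the coordinates of the crossing point are analytic integrals that separate orbits.

Let $\mathcal M$ be the complex phase space of triples $(q,v,r)$ with $r_{jk}^2=q_{jk}\cdot q_{jk}\neq0$. The dot product is extended bilinearly, and $|y|^2$ always means $y\cdot y$. On $\mathcal M$ we have $U=\sum m_jm_k/r_{jk}$, and $(q,v)$ are local coordinates. For $d=2$ put
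$$\mathcal M_{h,c}=\{Q=P=0,\ H=h,\ C=c\}\subset\mathcal M .$$
This variety is irreducible, of dimension $4n-6$, for all $h,c\in\mathbb C$ [11, §2].

**Theorem B.** *Let $d=2$. For every $(h,c)\in\mathbb C^2$, every rational first integral on $\mathcal M_{h,c}$ is constant.*

This strengthens the theorem of [11] from a complete set of integrals to a single integral, and settles the case $(0,0)$ excluded there. We make no claim about real-analytic integrals defined only on one common level of $H$ and $C$.

### Method

Section 3 shows that a real-analytic integral is invariant under all commutators of the complex monodromy of a homothetic orbit. The proof braids the complex collision points of nearby Kepler ellipses. The general idea of extracting real-analytic obstructions from complex monodromy is due to Ziglin [17].

Combot [5] computed commutators along this same orbit at order two. Section 4 treats them at all orders at once, using the logarithmic term in Chazy's expansion at infinity [4, 7]. This produces an infinite family of functions that commute with every integral. Sections 5 and 6 compute these functions when the bodies pass far from one another, and show that they leave room only for the classical integrals.

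## 2. Preliminaries

We write $X_g=(\nabla_vg,-\nabla_qg)$ and $\{f,g\}=X_gf$. The *$\varepsilon$-system* is
$$\ddot q=-\varepsilon\nabla U(q),\qquad H_\varepsilon=K+\varepsilon U .$$
Newton's problem is $\varepsilon=-1$, and the *repulsive* problem is $\varepsilon=1$. We use three changes of variables.

- The map $S_\lambda(q,v,r)=(\lambda q,v,\lambda r)$ sends orbits of the $\varepsilon$-system to orbits of the $\lambda\varepsilon$-system. It preserves energy, multiplies $C$ and $Q$ by $\lambda$, and multiplies Poisson brackets by a constant.
- The map $(q,v,r)\mapsto(q,iv,r)$ sends complex repulsive orbits to Newtonian ones.
- For $\lambda>0$, the map $(q,v)\mapsto(\lambda q,\lambda^{-1/2}v)$ permutes Newtonian orbits and divides $H$ by $\lambda$.

A germ $F$ of meromorphic first integral can be continued along every path in a complex orbit. Indeed, such a path is obtained by flowing along a path in complex time. Following the same time path from nearby points gives germs of biholomorphisms $\varphi_s$, and the continuation is $F\circ\varphi_s^{-1}$.

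**Lemma 1.** *Let $F$ be a meromorphic first integral on an open set $\Omega_{\mathbb C}\subset\mathcal M$. Let $c_\theta$, for $\theta$ in an interval, be a continuous family of loops, each lying in a complex orbit and based in $\Omega_{\mathbb C}$. If continuation along $c_\theta$ returns the germ of $F$ for one $\theta$, it does so for all $\theta$.*

*Proof.* Continuation along $c_{\theta_0}$ is given by a finite chain of functions on open sets. The same chain serves for all nearby $\theta$. Its last function is defined on a ball about the base point. By the identity theorem, its germ equals that of $F$ at all points of the ball or at none. So the property is locally constant in $\theta$. ∎

**Lemma 2.** *Let $\Psi_s$, $s\in\mathbb C^k$, be germs of biholomorphisms fixing a point, whose Taylor coefficients are polynomials in $s$. If a meromorphic germ $f$ satisfies $f\circ\Psi_s=f$ for all $s\in(2\pi i\mathbb Z)^k$, it does so for all $s$.*

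*Proof.* Write $f=f_1/f_2$. Each Taylor coefficient of $(f_1\circ\Psi_s)f_2-(f_2\circ\Psi_s)f_1$ is a polynomial in $s$ vanishing on $(2\pi i\mathbb Z)^k$. ∎

The polynomial hypothesis is preserved by composition and by holomorphic changes of coordinates.

## 3. From real analyticity to complex monodromy

Let $F$ be as in Theorem A. It extends meromorphically to some neighbourhood $\Omega_{\mathbb C}$ of $\Omega$ in $\mathcal M$. We assume nothing about the size of this neighbourhood. By scaling, take $h=-\frac12\langle a,a\rangle$.

Complexify $\mathcal K$, with $z_\pm=z_1\pm iz_2$, $r^2=z_+z_-$ and $r_{jk}=r|a_{jk}|$. For $b,b'\in\mathbb C$ with $N=1+bb'\ne0$, set
$$z_+=-\frac{(\zeta-b)^2}{N\zeta},\quad z_-=-\frac{(1-b'\zeta)^2}{N\zeta},\quad r=\frac{(\zeta-b)(1-b'\zeta)}{N\zeta},\quad dt=\frac{r\,d\zeta}{i\zeta}.$$
Differentiation gives
$$\dot z_+=-i\,\frac{\zeta+b}{1-b'\zeta},\qquad \dot z_-=i\,\frac{1+b'\zeta}{\zeta-b},\qquad \ddot z_\pm=-\frac{z_\pm}{r^3},\qquad \frac{\dot z_+\dot z_-}2-\frac1r=-\frac12 .$$
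These formulas define a holomorphic map $\psi(b,b',\zeta)\in\mathcal M$. For fixed $b,b'$, it parametrizes a complex orbit of energy $h$ by $\zeta\in\mathbb C^*\setminus\{b,1/b'\}$.

When $b=b'\geq0$ and $|\zeta|=1$, the point $\psi(b,b',\zeta)$ lies in $\mathcal K_h$. The real orbit is a circle for $b=0$, a homothetic orbit for $b=1$, and an ellipse otherwise. Put
$$x_0=\psi(1,1,-1)=(2a,0).$$

**Proposition 3.** *Continuation along the homothetic orbit $\psi(1,1,\cdot)$ over any loop in the commutator subgroup of $\pi_1(\mathbb C^*\setminus\{1\},-1)$ returns the germ of $F$ at $x_0$.*

*Proof.* Choose $0<\delta<1$ such that $\psi(b,b,-1)\in\Omega_{\mathbb C}$ whenever $|\log b|\le\delta$. Put $b_0=e^{-\delta}$ and
$$\pi_1=\pi_1(\mathbb C^*\setminus\{b_0,1/b_0\},-1).$$
We compose loops from left to right. The group $\pi_1$ acts on the right, by continuation along $\psi(b_0,b_0,\cdot)$, on germs of first integrals at the base point. Let $\Gamma$ be the stabilizer of $F$.

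Let $\Delta=\{|\log\zeta|\le2\delta\}$. Define the following loops.

- The loop $\ell$ is the counterclockwise unit circle.
- The loop $\gamma_0$ follows $\ell$ until it enters $\Delta$, goes straight towards $b_0$ in the coordinate $\log\zeta$, circles $b_0$ counterclockwise, and returns the same way.
- The loop $\gamma_1$ is defined likewise with $1/b_0$.
- The loop $\alpha$ follows $\ell$ outside $\Delta$, and bypasses $\Delta$ along the arc of $\partial\Delta$ inside the unit disc.

Then $\gamma_0$ lies in $|\zeta|\le1$ and $\gamma_1$ lies in $|\zeta|\ge1$. The loops $\ell,\gamma_0,\gamma_1$ generate $\pi_1$. We have $\ell=\gamma_0\alpha$, and $\gamma_1\gamma_0$ represents $\partial\Delta$.

*Step 1: moving around the homothetic orbit.* Let $\kappa_\theta$ be the homeomorphism of $\mathbb C^*$ that rotates the coordinate $\log\zeta$ on $\Delta$ through the angle $\theta\chi(|\log\zeta|)$ and is the identity elsewhere. Here $\chi$ is smooth, equals $1$ on $[0,\delta]$, and vanishes on $[2\delta,\infty)$.

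It carries the punctures $b_0^{\pm1}$ to $b(\theta)^{\pm1}$, where $b(\theta)=\exp(-\delta e^{i\theta})$. The half twist $\kappa_\pi$ induces an automorphism $\sigma$ of $\pi_1$ that fixes $\alpha$ and $\gamma_1\gamma_0$, and sends $\gamma_0$ to $\gamma_1$.

For $\nu\in\mathbb Z$, apply Lemma 1 to the loops
$$\psi\bigl(b(\theta),b(\theta),\kappa_{\theta+\nu\pi}\circ\ell\bigr).$$
At $\theta=-\nu\pi$ the loop is a real ellipse contained in $\Omega$, so it returns $F$. At $\theta=0$ we obtain $\sigma^\nu(\ell)\in\Gamma$. With $\gamma_\nu=\sigma^\nu(\gamma_0)$, this says that $\gamma_\nu\alpha\in\Gamma$ for all $\nu$.

Hence $\Gamma$ contains the group $\Lambda$ generated by all $\gamma_\nu\gamma_{\nu+1}^{-1}$. The product $\gamma_{\nu+1}\gamma_\nu$ is independent of $\nu$, so
$$\gamma_\nu^{-1}\gamma_{\nu+1}=\gamma_{\nu-1}\gamma_\nu^{-1}.$$
Thus $\Lambda$ is generated by the elements $\gamma_\nu\gamma_0^{-1}$, and also by the elements $\gamma_0^{-1}\gamma_\nu$. These two families are conjugate by $\gamma_0$, so $\gamma_0$ normalizes $\Lambda$. Since $\gamma_1\in\Lambda\gamma_0$, we conclude that
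$$\ell\in\Gamma,\qquad \gamma_0^\nu\gamma_1^{-\nu}\in\Gamma\quad(\nu\in\mathbb Z).\tag{1}$$

*Step 2: moving around the circular orbit.* Move $(b,b')$ along the real diagonal from $(b_0,b_0)$ to $(\eta,\eta)$. Then follow $(\eta e^{i\theta},\eta)$ for $0\le\theta\le2\pi$, and return along the diagonal. For small $\eta>0$ the base points $\psi(b,b',-1)$ stay in $\Omega_{\mathbb C}$.

Carry the punctures $b,1/b'$ along by an isotopy fixing the unit circle. On the first leg use radial maps, and on the last leg undo them. On the middle leg use $\zeta\mapsto\zeta e^{i\theta\tilde\chi(|\zeta|)}$, where $\tilde\chi=1$ on $(0,\eta]$ and $\tilde\chi=0$ on $[1,\infty)$.

The resulting homeomorphism is the identity outside the unit disc and a Dehn twist along the boundary inside it. It therefore fixes $\gamma_1$ and conjugates $\gamma_0$ by $\ell^{\pm1}$. By Lemma 1, this automorphism and its inverse preserve $\Gamma$. So (1) gives
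$$\ell\gamma_0^\nu\ell^{-1}\gamma_1^{-\nu}\in\Gamma\quad(\nu\in\mathbb Z).\tag{2}$$

*Step 3: the action is cyclic.* By (1), we can define $F_\nu=F\cdot\gamma_0^\nu=F\cdot\gamma_1^\nu$. By (2) and $F\cdot\ell=F$, we have $F_\nu\cdot\ell^{-1}=F_\nu$. Thus $\ell$ fixes every $F_\nu$, while $\gamma_0$ and $\gamma_1$ both send $F_\nu$ to $F_{\nu+1}$. So $\pi_1$ acts on the orbit of $F$ through a cyclic group, and $[\pi_1,\pi_1]\subset\Gamma$.

Finally, every class in $\pi_1(\mathbb C^*\setminus\{1\},-1)$ has a representative avoiding $\Delta$. Apply Lemma 1 to commutators of such loops, letting $b=b'$ increase from $b_0$ to $1$. ∎

## 4. The monodromy at infinity

Let $\xi_*$ be a complex configuration with all $|(\xi_*)_{jk}|^2\ne0$. A choice of square roots defines $U$ near $\xi_*$. We extend it homogeneously to configurations $t\xi$, and write $w=w(\xi)=\nabla U(\xi)$. Rotation invariance gives $C(w,\xi)=0$.

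The next lemma is Chazy's expansion [4]; see also [7, 8]. We include a proof because we need complex parameters.

**Lemma 4.** *There is a function $\rho(\xi,u,y,\varepsilon)$, holomorphic for $\xi$ near $\xi_*$, $|\varepsilon|<2$ and small $(u,y)\in\mathbb C\times\mathbb C^{nd}$, and vanishing when $(u,y)=0$ or $\varepsilon=0$, with the following properties.*

1. *For every $p$ and every branch of $\log t$, the function*
$$q(t)=t\xi+p+\varepsilon w\log t+\rho\Bigl(\xi,\frac1t,\frac{p+\varepsilon w\log t}{t},\varepsilon\Bigr)\tag{3}$$
*solves the $\varepsilon$-system wherever it is defined.*
2. *It is the only solution equal to $t\xi+p+\varepsilon w\log t+o(1)$ as $t\to+\infty$.*
3. *Its energy is $K(\xi)$ and its angular momentum is $C(p,\xi)$. For fixed $t$, the map $(p,\xi)\mapsto(q(t),\dot q(t))$ is symplectic.*

*Proof.* Use a Hermitian norm, and choose $c_1\ge1$ bounding $\|\varepsilon w\|$. For $s\geq 1$ put
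$$u_s=u/s,\qquad y_s=(y+\varepsilon uw\log s)/s.$$
The domain $|u|<\eta/c_1$, $\|y\|<\eta$ is preserved by $(u,y)\mapsto(u_s,y_s)$. On holomorphic functions bounded by $1$ on this domain, consider the operator
$$\rho\longmapsto-\varepsilon\int_1^\infty\frac{s-1}{s^2}\Bigl[\nabla U\bigl(\xi+y_s+u_s\rho(u_s,y_s)\bigr)-\nabla U(\xi)\Bigr]ds .$$
The bracket is $O(\eta(1+\log s)/s)$. So the values of the operator and its Lipschitz constant are both $O(\eta)$. For small $\eta$ it has a fixed point, holomorphic in all variables and vanishing as stated.

If $(u,y)$ are the arguments in (3) at time $t$, then $(u_s,y_s)$ are the arguments at time $st$. The fixed point equation becomes
$$\rho(t)=-\varepsilon\int_t^\infty(t'-t)\bigl[\nabla U(q(t'))-w/t'^2\bigr]dt',$$
with the integral taken along a ray. Differentiating twice proves the first assertion.

The difference $e$ of two solutions as in the second assertion tends to $0$ and satisfies $\ddot e=O(t^{-3}\|e\|)$. Integrating twice gives $\sup_{t\ge T}\|e\|\le O(T^{-1})\sup_{t\ge T}\|e\|$. Hence $e=0$.

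The energy, the angular momentum and the form $\langle dq\wedge d\dot q\rangle$ are independent of $t$. Along a ray we have $\rho=O(|\log t|/|t|)$ and $\dot\rho=O(|\log t|/|t|^2)$, and the same holds for their derivatives in $(p,\xi)$. Also $\langle dw\wedge d\xi\rangle=0$ and $C(w,\xi)=0$. Letting $t\to\infty$ gives the limits $K(\xi)$, $C(p,\xi)$ and $\langle dp\wedge d\xi\rangle$. ∎

Consider now the real repulsive problem. Its flow is complete, by conservation of energy. Let $\mathcal H_\pm$ be the set of states whose velocities have a limit $\xi_\pm$, with pairwise distinct components, as $t\to\pm\infty$.

On $\mathcal H_+$ we have $\ddot q=O(t^{-2})$, hence $q=t\xi_++O(\log t)$, and hence $\ddot q=-w/t^2+O(t^{-3}\log t)$. So the solution has the form (3). By Lemma 4, $\mathcal H_+$ is open and $(p,\xi_+)$ are analytic symplectic coordinates on it. The time reversal $\mathcal R(q,v)=(q,-v)$ gives the same statement for $\mathcal H_-$.

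Repulsive Kepler orbits have nonzero limiting velocities, so $\mathcal K\subset\mathcal H_+\cap\mathcal H_-$. Let $\mathcal B$ be the connected component of $\mathcal H_+\cap\mathcal H_-$ containing $\mathcal K$. On $\mathcal B$ define the analytic first integrals
$$A_\pm=U(\xi_\pm),\qquad G_\nu=X_{A_-}^{\,\nu}A_+\quad(\nu\ge1).$$

**Proposition 5.** *Let $F$ be as in Theorem A. The germ $f(q,v)=F(q,iv)$ at $x_0=(2a,0)$ Poisson commutes with $H_1$ and with every $G_\nu$.*

*Proof.* The germ $f$ is a first integral of the repulsive problem. The repulsive solution through $x_0$ is
$$q=(1+\cosh\tau)a,\qquad t=\tau+\sinh\tau,\qquad v=\tanh(\tau/2)\,a .$$
Its image under $v\mapsto iv$ is $\psi(1,1,-e^\tau)$, and its limiting velocities are $\xi_\pm=\pm a$.

Let $\Phi_\pm^s$ be the Hamiltonian flow of $B_\pm=H_1+A_\pm$. In the coordinates of $\mathcal H_+$,
$$\Phi_+^s(p,\xi)=\bigl(p+s(\xi+w(\xi)),\ \xi\bigr).$$
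Since $a+w(a)=0$, this is, for every $s\in\mathbb C$, a germ fixing $x_0$. Its Taylor coefficients are polynomials in $s$. The same holds for $\Phi_-^s=\mathcal R\Phi_+^{-s}\mathcal R$.

For large $T$, let $\tau$ follow the segments $0\to T\to T+2\pi i\to2\pi i$. This is a loop $\omega_+$ in the variable $\zeta=-e^\tau$. On the middle segment $t$ is large, goes once around the origin, and ends at its initial value plus $2\pi i$.

Continuing (3) along this segment therefore replaces $t$ by $t+2\pi i$, and $\log t$ by $\log(t+2\pi i)+2\pi i$. By the uniqueness in Lemma 4, the new solution has parameters $(p+2\pi i(\xi+w),\xi)$. The first and last segments have opposite time increments. So the flow along $\omega_+$ is $\Phi_+^{2\pi i}$. Replacing $\tau$ by $-\tau$ gives a loop $\omega_-$ whose flow is $\Phi_-^{-2\pi i}$.

Proposition 3 now gives
$$f\circ\Phi_-^{-s}\circ\Phi_+^{s'}\circ\Phi_-^{s}\circ\Phi_+^{-s'}=f$$
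for $s,s'\in2\pi i\mathbb Z$. By Lemma 2 this holds for all $s,s'$. Differentiating at $s'=0$, we obtain
$$\{f,\ B_+\circ\Phi_-^s-B_+\}=0 .$$
Differentiating $\nu\ge1$ times at $s=0$ gives $\{f,X_{B_-}^\nu B_+\}=0$. Since $H_1$ commutes with $A_\pm$, we have $X_{B_-}^\nu B_+=G_\nu$. ∎

## 5. Weak scattering

From now on $w=\nabla U(v)$, unless another argument is indicated. Put
$$\mu_{jk}=\frac{m_jm_k}{|v_{jk}|},\qquad L_{jk}=|q_{jk}\wedge v_{jk}|^2=|q_{jk}|^2|v_{jk}|^2-(q_{jk}\cdot v_{jk})^2 .$$
Let $x_*=(q_*,v_*)$ be a real or complex point at which all $|v_{jk}|^2$ and $L_{jk}$ are nonzero. Fix square roots $|v_{jk}|$, positive in the real case.

Consider a path in the $t$-plane from $-\infty$ to $+\infty$ that passes through $0$ and follows the real axis outside a compact set. Call it *admissible* if the mutual distances of $q_*+tv_*$ have continuous nonzero branches $r_{jk}(t)$ along it, with $r_{jk}(t)/|t|\to|v_{jk}|$ at both ends. For real $x_*$ the real axis is admissible.

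Given an admissible path, continue the solutions (3), and their time-reversed counterparts, along it to $t=0$. This gives two maps $(p,\xi)\mapsto(q(0),\dot q(0))$. They are holomorphic in $(p,\xi,\varepsilon)$ near $(x_*,0)$, and equal the identity for $\varepsilon=0$. Inverting them, we obtain functions
$$\xi_\pm^\varepsilon,\qquad A_\pm^\varepsilon=U(\xi_\pm^\varepsilon),\qquad G_\nu^\varepsilon=X_{A_-^\varepsilon}^{\,\nu}A_+^\varepsilon,$$
holomorphic in $(x,\varepsilon)$ near $(x_*,0)$.

**Lemma 6.** *Let $D=X_{U(v)}$, the derivative with respect to $q$ in the direction $w$. For $\nu\geq1$,*
$$G_\nu^\varepsilon=\varepsilon g_\nu+O(\varepsilon^2),\qquad g_\nu=D^{\nu+1}\sum_{j<k}\mu_{jk}\log L_{jk}.$$

*Proof.* We have $\xi_\pm^\varepsilon=v+O(\varepsilon)$ and $\xi_+^\varepsilon-\xi_-^\varepsilon=-\varepsilon\int\nabla U(q(t))\,dt$. The integrand is uniformly $O(|t|^{-2})$ at infinity. By dominated convergence and holomorphy in $\varepsilon$,
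$$A_+^\varepsilon-A_-^\varepsilon=\varepsilon\sum_{j<k}m_jm_k\,w_{jk}\cdot\int\frac{q_{jk}+tv_{jk}}{r_{jk}(t)^3}\,dt+O(\varepsilon^2).$$
Fix a pair and drop its indices. Write $q+tv=q^\perp+t'v$, where $q^\perp\cdot v=0$. A primitive of the integrand is
$$\frac{t'q^\perp}{|q^\perp|^2\,r}-\frac{v}{|v|^2\,r}.$$
So the integral equals $2q^\perp/(|v|\,|q^\perp|^2)$. Since $L=|v|^2|q^\perp|^2$, this gives
$$A_+^\varepsilon-A_-^\varepsilon=\varepsilon D\sum\mu_{jk}\log L_{jk}+O(\varepsilon^2).$$
Apply $X_{A_-^\varepsilon}=D+O(\varepsilon)$ to this identity $\nu$ times. ∎

## 6. The Lie algebra of the leading terms

Call a point *good* if all $|v_{jk}|^2$, $L_{jk}$ and $|w_{jk}\wedge v_{jk}|^2$ are nonzero, and the monic quadratic polynomials
$$R_{jk}(s)=\frac{|(q_{jk}+sw_{jk})\wedge v_{jk}|^2}{|w_{jk}\wedge v_{jk}|^2}\qquad(j<k)$$
are pairwise coprime.

Good points are dense among real points. Indeed,
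$$w_{12}\wedge v_{12}=\sum_{l\ge3}m_l\,(v_{l1}\wedge v_{12})\bigl(|v_{1l}|^{-3}-|v_{2l}|^{-3}\bigr).\tag{4}$$
This is unbounded when $v_3\to v_1$ in a direction transverse to $v_{12}$. By analyticity it is generically nonzero, and the same holds for the other pairs. Here we use $n\ge3$ and $d\geq 2$.

Next fix such a $v$. Given two different pairs, name them so that the first is $\{j,k\}$ and the second does not contain $j$. Take $q_j=w_{jk}$ and all other positions zero. The two polynomials become $(s+1)^2$ and $s^2$. So their resultant is a nonzero polynomial in $q$, which proves density.

**Lemma 7.** *Near a good point, each $|v_{jk}|$ and each $L_{jk}$ is a holomorphic function of finitely many $g_\nu$.*

*Proof.* We have
$$g_\nu=\partial_s^{\nu+1}\big|_{s=0}\sum\mu_{jk}\log R_{jk}(s).$$
Regard the right-hand sides as functions of independent variables: the $\mu_{jk}$ and the two lower coefficients of each $R_{jk}$. Suppose that a variation $\delta$ of these variables kills them all. Then the rational function
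$$\sum_{j<k}\left(\delta\mu_{jk}\frac{R_{jk}'}{R_{jk}}+\mu_{jk}\Bigl(\frac{\delta R_{jk}}{R_{jk}}\Bigr)'\right)$$
is constant.

Its residue at a root of $R_{jk}$ is $\delta\mu_{jk}$ times the multiplicity of that root. Hence all $\delta\mu_{jk}$ vanish. By coprimality, each $\delta R_{jk}/R_{jk}$ then has no pole. Since $\deg\delta R_{jk}\le1$, we get $\delta R_{jk}=0$.

By the inverse function theorem, the $\mu_{jk}$ and the coefficients of the $R_{jk}$ are holomorphic functions of finitely many $g_\nu$. So are the $|v_{jk}|$. By (4) and polarization, $|w_{jk}\wedge v_{jk}|^2$ is a rational function of the mutual distances of the velocities. Finally, $L_{jk}=R_{jk}(0)\,|w_{jk}\wedge v_{jk}|^2$. ∎

Let $\mathfrak l$ be the Lie algebra generated by $K$ and the $g_\nu$ under the Poisson bracket. Call a tangent vector $(\delta q_j,\delta v_j)$ *Galilean* if it is a sum of

- a rotation $(\Xi q_j,\Xi v_j)$, with $\Xi$ skew;
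- a translation $(\beta,0)$;
- a boost $(0,\beta')$;
- a multiple of $X_K=(v_j,0)$.

Let $\mathcal S$ be the span of the $v_{jk}$. Call a good point *very good* if no three $v_j$ are collinear, and each of the following two families is either affinely independent or affinely spans its ambient space: the $v_j$, and the projections of the $q_j$ to $\mathcal S^\perp$. Very good points are dense among real points. For $d=2$, every good point with no three $v_j$ collinear is very good.

**Lemma 8.** *Let $x$ be very good, and real if $d>2$. Every tangent vector at $x$ that annihilates $\mathfrak l$ is Galilean.*

*Proof.* We use the infinitesimal rigidity of a complete graph. Suppose points $y_j$ are affinely independent or affinely spanning, and $y_{jk}\cdot\delta y_{jk}=0$ for all $j,k$. Then $\delta y_j=\Xi y_j+\beta$ with $\Xi$ skew.

To see this, reduce to $y_1=\delta y_1=0$. Polarization gives $y_j\cdot\delta y_k+y_k\cdot\delta y_j=0$. So $y_j\mapsto\delta y_j$, on a maximal linearly independent subfamily, extends to a skew map $\Xi$. If other points remain, this subfamily is a basis. Then $\delta y_k-\Xi y_k$ is orthogonal to a basis and vanishes. The spanning case works equally over $\mathbb C$.

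Now let $Y=(\delta q,\delta v)$ annihilate $\mathfrak l$. By Lemma 7 and the chain rule, it annihilates
$$|v_{jk}|^2,\qquad L_{jk},\qquad \{L_{jk},|v_{jl}|^2\}=\frac4{m_j}|v_{jk}|^2\;q_{jk}\cdot v_{jl}^\perp .$$
Here $j,k,l$ are distinct, and $\perp$ denotes projection orthogonal to $v_{jk}$. Galilean vectors also annihilate these three families, so we may subtract them from $Y$.

By the first family and rigidity, we can arrange $\delta v=0$.

The third family then gives $\delta q_{jk}\cdot v_{jl}^\perp=0$ for all $l$. So the $\mathcal S$-component of $\delta q_{jk}$ has the form $\tau_{jk}v_{jk}$. Summing around a triangle gives
$$\tau_{jk}v_{jk}+\tau_{kl}v_{kl}+\tau_{lj}v_{lj}=0.$$
The triangle is nondegenerate, so its three coefficients agree. Hence all $\tau_{jk}$ agree. After subtracting a multiple of $X_K$ and a translation, all $\delta q_j$ lie in $\mathcal S^\perp$. For $d=2$ this finishes the proof.

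In general, the second family now gives $q_{jk}\cdot\delta q_{jk}=0$. Rigidity in $\mathcal S^\perp$ gives $\delta q_j=\Xi q_j+\beta$, with $\Xi$ skew and zero on $\mathcal S$. Since $\Xi v_j$ is independent of $j$, the remaining vector is the sum of a rotation, a translation and a boost. ∎

## 7. Proof of Theorem A and its corollary

Let $s_0$ be the maximal rank of $d(K,P,C,Q\wedge P)$. Take $x_*=(a,Ja)$ in Section 5, with the real axis as path. Let $\mathcal V$ be a small real ball about $x_*$, and choose a very good point $x\in\mathcal V$ with $P\ne0$.

A vector at $x$ that annihilates $\mathfrak l$ is Galilean by Lemma 8. It also annihilates $K$, so its boost $\beta'$ satisfies $\beta'\cdot P=0$. Let $e$ be the constant vector $P(x)$. At $x$, the Hamiltonian vector field of
$$(Q\cdot\beta')(P\cdot e)-(Q\cdot e)(P\cdot\beta')$$
is $-|e|^2$ times this boost, plus a translation. Rotations and translations are generated by $C$ and $P$. So our vector lies in the span of the Hamiltonian vector fields of $K,P,C,Q\wedge P$, which has dimension at most $s_0$.

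It follows that some $2nd-s_0$ elements among $K$, the $g_\nu$ and their iterated brackets have independent differentials at $x$. By Lemma 6, the corresponding expressions in $H_\varepsilon$ and $\varepsilon^{-1}G_\nu^\varepsilon$ are independent at $x$ for small $\varepsilon>0$.

The map $S_{1/\varepsilon}$ sends the $\varepsilon$-system to the repulsive problem and preserves limiting velocities. It sends $\mathcal V$ into $\mathcal H_+\cap\mathcal H_-$ and $x_*$ into $\mathcal K$. Hence it sends $\mathcal V$ into $\mathcal B$. So the Lie algebra generated on $\mathcal B$ by $H_1$ and the $G_\nu$ contains $2nd-s_0$ functions that are independent at some point. As $\mathcal B$ is connected, they are independent on a dense open set, and in particular at generic points near $x_0$.

Apply Proposition 5 to $F$ and to every component of $\mathcal I$. By the Jacobi identity, all the resulting germs commute with these $2nd-s_0$ functions. Therefore
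$$\operatorname{rank}d(F,\mathcal I)\le s_0$$
near $x_0$. By analytic continuation this holds throughout $\Omega$, wherever $F$ is analytic.

On the other hand, $d(K-\varepsilon U,P,C,Q\wedge P)$ has rank at least $s_0$ somewhere when $\varepsilon>0$ is small. By scaling, so does $d\mathcal I$. Thus the maximal rank of $d\mathcal I$ is $s_0$, and $dF$ lies in the span of $d\mathcal I$ wherever that rank is attained. The constant rank theorem completes the proof. ∎

*Proof of the corollary.* Separate the centre of mass and use the scaling $(q,v)\mapsto(\lambda q,\lambda^{-1/2}v)$. This identifies the connected open set of states with negative barycentric energy with $M_h\times\mathbb R_{>0}\times\mathbb R^{2d}$. The projection to $M_h$ sends orbits to orbits, so an integral $F$ on $M_h$ pulls back to one covered by Theorem A. The components of $\mathcal I$ are functions of $C|_{M_h}$ and of the last two factors. Hence $dF$ generically lies in the span of $dC$ on $M_h$. ∎

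## 8. Proof of Theorem B

We work in the complex barycentric space $Q=P=0$, of dimension $4n-4$. Lemmas 4 and 6 apply there unchanged. Restriction to this space preserves brackets of translation-invariant functions. The Galilean vectors tangent to it are spanned by $X_K$ and $X_C$. So, by Lemma 8, the differentials of $\mathfrak l$ have rank at least $4n-6$ at every very good point.

For $y\in\mathbb C^2$ write $y^\pm=y_1\pm iy_2$, so that $|y|^2=y^+y^-$.

**Step 1. There is a very good point $x_*$ with $K=h$ and $C=0$ that has an admissible path.**

The quadric $K(v)=h$ in $\mathbb C^{2n-2}$ is irreducible. The quadratic forms
$$|v_{jk}|^2,\qquad |v_j|^2,\qquad v_j\wedge v_k,\qquad v_{jk}\wedge v_{jl}$$
are nonzero, and none is definite on real vectors. So none is a multiple of $K$, and all are generically nonzero on the quadric.

We claim that (4) is also generically nonzero there, for every choice of square roots. The product of (4) over all these choices is a homogeneous rational function. It therefore suffices to treat the cone $h=0$, which is $\sum m_jv_j^+v_j^-=0$.

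Choose a barycentric $v^+$ with nonzero entries, whose only coincidence is $v_1^+=v_3^+$. Since $n\ge3$, the equation of the cone is then not of the form $v_j^-=v_k^-$. So we can solve it with $v^-$ having distinct entries. At this point only $|v_{13}|^2$ vanishes, and $v_{13}\wedge v_{12}\neq0$. As we approach it through generic points of the cone, exactly one term of (4) tends to infinity. This proves the claim. The other pairs are treated in the same way.

Fix a generic $v$ on the quadric, together with square roots $|v_{jk}|$. In the plane,
$$R_{jk}(s)=(s-s_{jk})^2,\qquad s_{jk}=-\frac{q_{jk}\wedge v_{jk}}{w_{jk}\wedge v_{jk}},$$
and $|q_{jk}+tv_{jk}|^2$ vanishes at $t_{jk}^\pm=-q_{jk}^\pm/v_{jk}^\pm$. We want the $s_{jk}$ to be nonzero and distinct, and likewise the $t_{jk}^\pm$.

Each requirement is the nonvanishing of a translation-invariant linear form in $q$. In each of these forms, some $q_j$ enters through a nonzero multiple of $q_j\wedge v_{jk}$ or of $q_j^\pm$. In the translation-invariant form $C(\cdot,v)$, it enters through $m_jq_j\wedge v_j$. Since $v_j\wedge v_k\ne0$ and $|v_j|^2\ne0$, none of our forms is proportional to $C(\cdot,v)$. So a generic $q$ with $C(q,v)=0$ meets all the requirements.

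The point $x_*=(q,v)$ is very good. Take any path through $0$ that avoids the $t_{jk}^\pm$ and follows the real axis outside a compact set. A loop around $t_{jk}^+$ changes the sign of $r_{jk}$ alone. Inserting such loops where needed makes the path admissible.

**Step 2. A rational integral commutes with $A_\pm^\varepsilon$.**

For small $\varepsilon\ne0$, the map $S_{-\varepsilon}$ identifies $\mathcal M_{h,c}$ with the level
$$Z=\{H_\varepsilon=h,\ C=-\varepsilon c\}$$
of the $\varepsilon$-system. Let $f$ be a rational first integral on $Z$. By Lemma 4, the vector fields $X_{A_\pm^\varepsilon}$, defined near $x_*$, are tangent to $Z$.

Take a point of $Z$ near $x_*$, with asymptotic parameters $(p_0,\xi_0)$ at $+\infty$. In this step $w=w(\xi)$. Formula (3) expresses $(q,\dot q,r)$ in terms of
$$\xi,\qquad u=1/t,\qquad y=(p+\varepsilon w\log t)/t .$$
These expressions are meromorphic near $(\xi_0,0,0)$ and holomorphic for $u\ne0$. By Lemma 4, the level $Z$ corresponds to
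$$\mathcal Y=\{K(\xi)=h,\ C(y,\xi)=-\varepsilon cu\},$$
which is smooth at $(\xi_0,0,0)$.

For fixed $u\ne0$, the map $(y,\xi)\mapsto(q,\dot q)$ is a local biholomorphism. So $\mathcal Y\cap\{u\neq0\}\to Z$ is an open map. As $Z$ is irreducible, $f$ pulls back to a meromorphic germ on $\mathcal Y$ at $(\xi_0,0,0)$.

This germ is invariant under the flow of $t\,d/dt$, which fixes $(\xi_0,0,0)$ and is given by
$$(\xi,u,y)\longmapsto\bigl(\xi,\ e^{-s}u,\ e^{-s}(y+s\varepsilon uw)\bigr).$$
For $s\in2\pi i\mathbb Z$ this is the shear $y\mapsto y+s\varepsilon uw$. These shears preserve $\mathcal Y$ for all $s$, because $C(w,\xi)=0$. By Lemma 2, they all preserve the germ of $f$.

Taking $t$ large, we conclude that $f$, as a function of $(p,\xi)$ near $(p_0,\xi_0)$, has zero derivative with respect to $p$ in the direction $w$. That is, $X_{A_+^\varepsilon}f=0$. By time reversal, $X_{A_-^\varepsilon}f=0$ as well.

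**Step 3. Conclusion.**

The differentials $dK$ and $dC$ are independent at $x_*$. So $Z$ has smooth points that tend to $x_*$ as $\varepsilon\to0$. By Step 1 and Lemmas 6 and 8, for small $\varepsilon$ the Lie algebra generated by $X_{H_\varepsilon}$ and $X_{A_\pm^\varepsilon}$ spans a space of dimension at least $4n-6$ near these points.

These vector fields are tangent to $Z$, which has dimension $4n-6$, and they annihilate $f$. So $f$ is constant on an open subset of $Z$. By irreducibility, it is constant. ∎
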